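# Zero and negative characterizing slopes for torus knots and instanton L-space knots

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A slope $r$ is *characterizing* for a knot $K\subset S^3$ if an orientation-preserving diffeomorphism $S^3_r(J)\cong S^3_r(K)$ forces $J=K$.

**Previous results.** Gabai proved that $0$ is characterizing for the unknot, the trefoils and the figure-eight knot [G1]. In fact all slopes are characterizing for these knots [KMOS, OS]. Baldwin–Sivek [BS4] and Merz–Santoro [MS] proved that $0$ is characterizing for infinite families of genus one knots. Baldwin–Sivek also showed that the $0$-*trace* detects every L-space knot, and that every non-positive trace detects each positive torus knot [BS3]. They point out that no integer $\le0$ was known to be characterizing for any positive torus knot other than the trefoil, not even $0$ for $T_{2,5}$.

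Some knots have infinitely many non-characterizing slopes [BMo]. Extending work of Ni–Zhang [NZ], McCoy showed that an L-space knot has only finitely many that are not negative integers [M1]. He suggested that it should have only finitely many altogether [M2].

**New results.** Call $K$ an *instanton L-space knot* if some positive surgery $Y$ on $K$ satisfies $\dim I^\#(Y)=|H_1(Y)|$.

**Theorem A.** *Zero is a characterizing slope for every torus knot. For the positive torus knot $T_{p,q}$, so is every integer less than $-2pq$.*

**Theorem B.** *If $K$ is an instanton L-space knot, every sufficiently negative integer is characterizing for $K$.*

**Corollary C.** *A knot that is an L-space knot in both instanton and Heegaard Floer homology has only finitely many non-characterizing slopes. In particular this holds for every knot with a lens space surgery, such as any torus knot or Berge knot.*

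To my knowledge, these are the first knots of genus greater than one known to be determined by their $0$-surgeries, or to have finitely many non-characterizing slopes. I do not settle whether $0$ characterizes every L-space knot.

**Method.** Our outline resembles the sieve that Baker and Moore used for Montesinos knots [BM]: reduce to fibered knots, discard those whose open books are overtwisted, and identify the survivors classically. They test tightness on explicit fibers. Our candidate $J$ is unknown, so its surgery must force tightness.

Baldwin–Sivek's work suggests using the cobordism map of the trace. The new step is to show that, in our cases, the *boundary* of the trace determines this map, because any instanton that could distinguish two traces would have negative energy. Comparing index with energy goes back to Fintushel–Stern [FS]; related filtrations appear in [KM, DLM].

## 2. Framed instanton homology

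We use complex coefficients. Let $X_r(K):S^3\to S^3_r(K)$ be the trace cobordism, $\Sigma$ a generator of its second homology, and $\mathbf 1$ a generator of $I^\#(S^3)$. We use the following published results.

**(I1)** [BS1, Theorems 1.16 and 5.1]. Let $W$ be a cobordism with $b_1(W)=0$, and let the surface $\omega\subset W$ specify a bundle. Then $I^\#(W,\omega)$ is a finite sum of components $I^\#(W,\omega;s)$, indexed by homomorphisms $s:H_2(W)\to\mathbb Z$. Inserting the Donaldson class of $c\in H_2(W)$ gives $\sum_s s(c)I^\#(W,\omega;s)$. The components have these properties.

- A nonzero component has $s$ characteristic. It also has $|s(F)|+F\cdot F\le 2g(F)-2$ for each embedded connected surface $F$ of positive genus and positive square.
- For $c$ in the second homology of the outgoing end, the image lies in the generalized $s(c)$-eigenspace of the operator defined by $c$.
- The composite of two components is the sum of the components of the union that restrict to them.
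- After a blow-up with exceptional sphere $E$, only components with $s(E)=\pm1$ survive. They equal the old ones times $1/2$, or times $-s(E)/2$ if $E$ is added to $\omega$.
- Adding $c\in H_2(W)$ to $\omega$ multiplies a component by $(-1)^{(s(c)+c\cdot c)/2+\omega\cdot c}$.

**(I2)** [Sc; BS2, §3]. For $r\in\mathbb Z$ there is an exact triangle of cobordism maps
$$I^\#(S^3)\to I^\#(S^3_r(K))\to I^\#(S^3_{r+1}(K))\to I^\#(S^3).$$
For $r=0$, either bundle on $S^3_0(K)$ may be used.

**(I3)** [BS2, Theorems 1.1 and 1.13]. There are integers $\nu=\nu^\sharp(K)$ and $r_0=r_0(K)\ge|\nu|$ such that
$$\dim I^\#(S^3_r(K))=r_0+|r-\nu|$$
unless $r=\nu=0$. If $\nu=0$, one of the two bundles on $S^3_0(K)$ gives dimension $r_0+2$.

**(I4)** Let $v_i$ and $v_i'$ be the components with $s(\Sigma)=2i$ of $I^\#(X_0(K),\omega)(\mathbf 1)$, for $\omega$ empty and $\omega$ the cocore, respectively. For nontrivial $K$ they vanish unless $|i|\le g(K)-1$. If $\nu>0$, exactly $\nu$ of the $v_i$ and exactly $\nu$ of the $v'_i$ are nonzero [BS2, Proposition 4.3]. If $\nu=0$, some $v_i$ or $v'_i$ is nonzero, by (I2) and (I3).

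**(I5)** A nontrivial instanton L-space knot is fibered, supports the tight contact structure, and has $\nu=r_0=2g-1$ [BS1, Theorem 1.15]. It is also prime [LY].

From now on, $n\ge0$ and
$$Y=S^3_{-n}(K)\cong S^3_{-n}(J).$$
For $k\equiv n\pmod 2$, let $z_k(K)\in I^\#(Y)$ be the component of $I^\#(X_{-n}(K),\emptyset)(\mathbf 1)$ with $s(\Sigma)=k$. Let $Z(K)$ be the span of these elements, and put
$$\xi_1=\sum z_k,\quad \xi_2=\sum kz_k,\quad \xi_3=\sum(-1)^{\frac{k-n}2}z_k,\quad \xi_4=\sum(-1)^{\frac{k-n}2}kz_k.$$
By (I1), these are the relative invariants of the trace for $\omega=\emptyset$ and $\omega=\Sigma$. They are defined by moduli spaces of dimension $0,2,0,2$. We use the same notation for $J$.

## 3. Index versus energy

We compute $I^\#(Y)$ in its $\mathbb Z/4$-graded model on $Y\#T^3$ [Sc]. The critical set of the Chern–Simons functional $CS$ is then $R(Y)=\operatorname{Hom}(\pi_1Y,SU(2))$, with no quotient by conjugation. The Hessian at $\alpha$ has nullity
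$$h(\alpha)=\dim Z^1(\pi_1Y;\operatorname{ad}\alpha).$$
Write $\theta$ for the trivial representation.

Let $X$ be either trace, and $X^\#:T^3\to Y\#T^3$ the associated cobordism. It has Euler characteristic $1$ and signature $\sigma(X)$, which is $0$ if $n=0$ and $-1$ otherwise. Since $X$ is simply connected, the bundle with $\omega=\emptyset$ has a unique flat connection $A_0$, and $H^1(X^\#;\operatorname{ad}A_0)=0$.

Normalize the rho invariant by $\rho(\partial W,V)=\operatorname{rk}(V)\sigma(W)-\sigma(W;V)$ for flat bundles $V$ over $W$. Let $\kappa$ denote the Chern–Weil instanton number. By the index theorem [APS, MMR], a connection on $X^\#$ decaying exponentially to $\alpha$ has index $8\kappa+\delta(\alpha)$, where
$$\delta(\alpha)=\tfrac12\big(\rho(Y,\operatorname{ad}\alpha)-h(\alpha)\big)-\tfrac32\big(1+\sigma(X)\big).\tag{1}$$
This number is the same for both traces.

Now let the holonomy perturbations tend to zero, and let $a$ be nondegenerate perturbed critical points converging to $\alpha$. Let $j(a)\in[0,h(\alpha)]$ count the zero modes that become positive. Call $\delta(\alpha)+j(a)$ the *level* of $a$. A perturbed instanton of index $d$ with limit $a$ satisfies
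$$d=8\kappa+\delta(\alpha)+j(a)+o(1),\qquad \kappa\ge-o(1).\tag{2}$$
So only generators of level at most $d$ can contribute to a $d$-dimensional moduli space. Since $R(Y)$ is compact, every sequence of perturbed critical points has a subsequence of this kind.

Define $y=y(\alpha)\in[0,1]$ by requiring that $\alpha$ send the meridian $\mu$ of $K$ to a matrix with eigenvalues $e^{\pm\pi iy}$. Let $S(y)$ be *minus* the Tristram–Levine signature of $K$ at $e^{2\pi iy}$, and let $\operatorname{nul}(y)$ be the nullity. Let $\mathbb C_y$ be the character $\mu\mapsto e^{2\pi iy}$. For $0<y<1$ and $r,ry\in\mathbb Z$, the Casson–Gordon formula ([CG, Lemma 3.1]; [Le] for $r=0$) reads
$$\rho(S^3_r(K),\mathbb C_y)=S(y)+\operatorname{sign}(r)-2ry(1-y).\tag{3}$$
Thus a noncentral abelian $\alpha\in R(Y)$ has
$$\delta(\alpha)=S(y)-\operatorname{nul}(y)+\begin{cases}2ny(1-y)-2,&n>0,\\-3,&n=0.\end{cases}\tag{4}$$
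A central $\alpha$ has $\delta=0$ if $n>0$, and $\delta=-3$ if $n=0$.

We consider the following conditions on $K$.

**(P₀)** Every nonabelian $\alpha\in R(Y)$ has $\delta(\alpha)>0$, and every abelian one has $\delta(\alpha)\ge-3$.

**(Pₙ), for $n\ge10$.** The polynomial $\Delta_K$ has no root $e^{2\pi iy}$ with $0\le y\le2/n$. Moreover $\delta(\alpha)>2$ for all $\alpha\in R(Y)$ except the abelian ones with $\min(y,1-y)\le 2/n$.

**Proposition 1.** *If $K$ satisfies (Pₙ), where $n=0$ or $n\ge10$, then $\xi_1(J)=\pm\xi_1(K)$. If $n\ge10$, the eight classes $\xi_i(J),\xi_i(K)$ span a space of dimension at most four.*

*Proof for $n\ge10$.* Abelian representations have $ny$ even. The excepted components of $R(Y)$ are Morse–Bott, and are points or $2$-spheres. Choose the perturbation to have two critical points on each of these spheres. This is possible because holonomy perturbations approximate any function on a compact submanifold [D, §5.5]. By (4), the levels are as follows.

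| $y$ | occurs for | levels |
|---|---|---|
| $0$ | all $n$ | $0$ |
| $2/n$ | all $n$ | $2-8/n,\ 4-8/n$ |
| $1$ | $n$ even | $0$ |
| $1-2/n$ | $n$ even | $2-8/n,\ 4-8/n$ |
| $1-1/n$ | $n$ odd | $-2/n,\ 2-2/n$ |

For either parity, exactly four generators have level at most $2$. By (2), they support cycles representing all eight classes.

The cycle for $\xi_1$ involves only levels $\le0$. The generator of level $-2/n$ cannot occur. Indeed, for $\omega=\emptyset$ the reducible connection with limit $y=1-1/n$ has $8\kappa=2(n-1)^2/n$. The index to this generator is therefore congruent to $2(n-1)^2/n-2/n=2n-4\equiv2\pmod4$.

So the limit is central and $\kappa=o(1)$, and the instanton is close to $A_0$. The connection $A_0$ has index zero and no infinitesimal deformations, so it is regular. Hence for both traces $\xi_1$ is represented by $\pm\theta$.

*Proof for $n=0$.* The abelian locus is a $3$-sphere containing $\theta$, and we normalize $CS$ to vanish on it. By (2) and (P₀), the limits of index zero instantons approach this locus, and $8\kappa\le3+o(1)$. For such limits $8\kappa$ approaches $4\mathbb Z$. Hence $\kappa=o(1)$. We now choose a perturbation for which $A_0$ is the only such solution.

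Take parallel copies $\gamma_u\subset Y$, $u\in D^2$, of a loop generating $H_1(Y)$. With a bump form $\beta_0\ge0$ on $D^2$, set
$$f(B)=\int_{D^2}\big(2-\operatorname{tr}\operatorname{hol}_{\gamma_u}B\big)\,\beta_0 .$$
Then $f\ge0$ and $\|\nabla f\|_{L^2}^2\le Cf$. Here and below, $C$ denotes constants independent of $\varepsilon$. On the abelian locus, $f$ vanishes only at $\theta$, where it has a nondegenerate minimum. For small $\varepsilon>0$, therefore, $\theta$ is a nondegenerate critical point of $CS+\varepsilon f$ with $j(\theta)=3$.

On the outgoing end use the equation
$$\dot B=-\nabla CS-\varepsilon\beta(t)\nabla f,$$
where $\beta$ increases from $0$ to $1$ on $[0,1]$. Use the unperturbed equation elsewhere. Then $A_0$ is a solution of index zero.

First, every critical point $a$ near the abelian locus satisfies
$$(CS+\varepsilon f)(a)\ge0.\tag{5}$$
To see this, note that $\|\nabla CS(a)\|\le C\varepsilon f(a)^{1/2}$. Near $\theta$ the functional $CS$ is Morse–Bott, so $|CS(a)|\le C\|\nabla CS(a)\|^2\le C\varepsilon^2f(a)$. Away from $\theta$, the function $f$ has a positive lower bound, while the Łojasiewicz inequality [MMR] gives $|CS(a)|=o(\varepsilon)$.

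Let $A$ be a possibly broken solution with such a limit $a$ and with small $\kappa$. Put $\Phi=\int_0^1f(B(t))\,dt$. By (5), its total energy satisfies
$$\mathcal E=\tfrac12\int_{t\le0}|F_A|^2+\int_{t\ge0}\|\dot B\|^2=-(CS+\varepsilon f)(a)+\varepsilon\int_0^1\beta'f\,dt\le C\varepsilon\Phi.\tag{6}$$
Let $X^\circ$ be the compact core together with the portion $0\le t\le1$ of the end. The equation gives
$$\|F_A\|^2_{L^2(X^\circ)}\le C(\mathcal E+\varepsilon^2\Phi)\le C\varepsilon\Phi.$$
The only flat connection on $X^\circ$ is $A_0$, and its $H^1$ vanishes. By Uhlenbeck compactness and gauge fixing, $A=A_0+b$ on $X^\circ$ with $\|b\|_{L^2_1}\le C\|F_A\|_{L^2}$. Since $A_0$ has trivial holonomy along each $\gamma_u$, we get
$$\Phi\le C\|b\|_{L^2}^2\le C\varepsilon\Phi.$$
For small $\varepsilon$ this forces $\Phi=\mathcal E=0$, so $A=A_0$.

A decaying solution $b$ of the linearized equation at $A_0$ satisfies (6) with each term replaced by its quadratic part. The same estimates give $d_{A_0}b=0$, so $b$ is pure gauge. As the index is zero, $A_0$ is regular.

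Finally, add a much smaller generic perturbation. By compactness and regularity, $\xi_1$ is represented by $\pm\theta$ for both traces. ∎

## 4. The surgery forces tightness

**Lemma 2.** *For any knot $J$, we have $\dim Z(J)\le\max\{1,\,n+\nu^\sharp(J)\}$.*

*Proof.* For large $M$, compose the maps of (I2) to obtain $G:I^\#(Y)\to I^\#(S^3_M(J))$. The union of the underlying cobordism with $X_{-n}(J)$ is a blow-up of $X_M(J)$. All its components vanish by adjunction, so $Z(J)\subset\ker G$.

Each factor of $G$ has a one-dimensional kernel if the dimension of $I^\#$ drops at that step, and is injective otherwise. By (I3), there are $\max\{0,n+\nu\}$ drops if $\nu\ne0$. If $\nu=0$, there are $n$ drops for $n\geq1$, and at most one for $n=0$. ∎

For $n\ge2$ we need functionals that separate the $z_k$. Attach $-1$-framed handles along $n$ meridians of $K$ to obtain $V:Y\to S^3_0(K)$. Then $H_1(V)=0$ and
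$$X_{-n}(K)\cup V\cong X_0(K)\,\#\,n\overline{\mathbb{CP}}{}^2,\qquad \Sigma=\Sigma_0-\textstyle\sum_j E_j,$$
where $\Sigma_0$ generates $H_2(X_0(K))$. The group $H_2(V)=\Sigma^\perp$ is generated by $\Sigma_0$ and the differences $E_j-E_l$.

For $i\in\mathbb Z$ and $e\in\{\pm1\}^n$, define $s$ by $s(\Sigma_0)=2i$ and $s(E_j)=e_j$. Put $u=s|_V$ and $k=s(\Sigma)=2i-\sum e_j$. The restriction $u$ determines $(i,e)$, except that the two constant sign vectors give the same $u$.

Let $D\subset V$ be the cocore of the first handle. In the union, $D$ is homologous to the cocore of $X_0(K)$ plus $\pm E_1$. By (I1), up to nonzero constants:

- If $e$ is nonconstant, the maps $I^\#(V,\emptyset;u)$ and $I^\#(V,D;u)$ send $z_k$ to $v_i$ and $v_i'$ respectively. They kill all other $z_l$.
- If $e$ is constant, they send the pair $(z_{2i-n},z_{2i+n})$ to $(v_i,v_i)$ and $(v'_i,-v'_i)$ respectively. They kill all other $z_l$.

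These statements hold for any knot in place of $K$.

**Proposition 3.** *Let $K$ be an instanton L-space knot of genus $g\geq1$ satisfying (Pₙ). Suppose either $n=0$ and $g\ge2$, or $n\ge\max\{10,2g-1\}$. Then $J$ is an instanton L-space knot of genus $g$. In particular, $J$ is fibered and supports the tight contact structure.*

*Proof.* It suffices to prove
$$\dim Z(J)\ge n+2g-1.\tag{7}$$
Indeed, Lemma 2 then gives $\nu^\sharp(J)\ge2g-1$. Computing $\dim I^\#(Y)$ from both knots gives $r_0(J)+\nu^\sharp(J)=2(2g-1)$. Since $r_0\ge\nu^\sharp$, both invariants equal $2g-1$, and (I3) and (I5) give the conclusion.

By (I4) and (I5), the classes $v_i(K)$ and $v_i'(K)$ are nonzero for all $|i|\le g-1$.

Suppose $n=0$. The class $\xi_1(K)$ has nonzero components in $2g-1$ generalized eigenspaces of the operator defined by a generator of $H_2(Y)$. By Proposition 1, so does $\xi_1(J)$. Its components are the $z_k(J)$, which proves (7).

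Now suppose $n>0$, and let
$$T=\{k\equiv n \bmod 2:\ |k|\le n+2g-2\}.$$
This set has $n+2g-1$ elements. For each $k\in T$, the calculation above gives a functional $\varphi_k$ on $I^\#(Y)$ that is $1$ on $z_k(K)$ and $0$ on every other $z_l(K)$. It factors through $I^\#(V,\emptyset;u_k)\oplus I^\#(V,D;u_k)$, where $u_k$ is the restriction of a characteristic $s_k$ with $s_k(\Sigma)=k$.

*Claim: if $\varphi_k$ and $\varphi_{k'}$ are both nonzero on the same $z_l(J)$, then $k\equiv k'\pmod{2n}$.*

By the composition law, there are characteristic classes $s,s'$ on $X_{-n}(J)\cup V$ that agree on $X_{-n}(J)$ and restrict to $u_k,u_{k'}$. The pieces and their union have $H_1=0$, so these homomorphisms are integral cohomology classes. The integral class $(s-s')/2$ vanishes on $X_{-n}(J)$. Hence $(u_k-u_{k'})/2$ restricts to zero on $Y$. The same class extends over $X_{-n}(K)$ as $(s_k-s_{k'})/2$, so its restriction to $H^2(Y)=\mathbb Z/n$ is $(k-k')/2$. This proves the claim.

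Let $U\subset\mathbb C^T$ be the image of $Z(J)$ under $(\varphi_k)_{k\in T}$. Split $\mathbb C^T$ into $n$ blocks according to $k \bmod 2n$. By the claim, $U$ is the direct sum of its intersections with the blocks. Since $n\ge2g-1$, each block has dimension one or two.

As $\xi_1(J)=\pm\xi_1(K)$, the space $U$ contains $(1,\dots,1)$. Thus $\dim U\ge n$, and Lemma 2 gives $\nu^\sharp(J)\ge0$. By (I4), some $v_i(J)$ or $v'_i(J)$ is nonzero.

Apply the nonconstant case above to $J$. This gives functionals dual to $z_l(J)$, killing all other components, for $n-1\geq4$ consecutive values of $l\equiv n \pmod 2$. The four coefficient sequences defining the $\xi_i$ are linearly independent on any four consecutive values. Hence $\xi_1(J),\dots,\xi_4(J)$ are linearly independent.

By Proposition 1, their span contains $\xi_2(K)$. So $U$ also contains the vector $(k)_{k\in T}$. The projections of this vector and of $(1,\dots,1)$ span every block. Therefore $U=\mathbb C^T$, which proves (7). ∎

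## 5. Proof of Theorem A

By mirroring and [G1], we may assume that $K=T_{p,q}$ with $p,q\ge2$, and that either $n>2pq$, or $n=0$ and $pq\ge10$. The knot $K$ has a positive lens space surgery, so it is an instanton L-space knot.

Put $N=pq+n$. Then $Y$ is Seifert fibered over the hyperbolic orbifold $S^2(p,q,N)$, so it is irreducible and atoroidal. The roots of $\Delta_K$ are simple and have the form $e^{2\pi ik/pq}$. The first has $k=1$.

**Lemma 4.** *We have $S=0$ on $(0,1/pq)$, $S(1/pq)=1$, and $S\ge2$ on $(1/pq,1/2]$. At roots in the last interval, $S\ge3$.*

*Proof.* Let $P=\{iq+jp:i,j\ge1\}$. For $x\le1/2$ with $pqx\notin\mathbb Z$, put $L=\lfloor pqx\rfloor$. Litherland's formula [Li] can be written
$$\tfrac12S(x)=\#\big(P\cap[pq-L,pq-1]\big)-\#\big(P\cap[1,L]\big).$$
Suppose $L\ge1$, and let $c\ge0$ be the largest multiple of $p$ with $c\le pq-L-2$. Since $\min P=p+q$, translation by $c$ maps $P\cap[1,L]$ into $P\cap[pq-L,pq-2]$. Also $pq-1\in P$. Hence $S(x)\ge2$. At a simple root, $S$ is the average of two one-sided limits that differ by $2$. ∎

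Let $\alpha\in R(Y)$ be nonabelian. As a representation of the knot group, it lies on an open arc along which the conjugacy classes of the two exceptional fibers are constant and $y$ is strictly monotone. The endpoints of the arc are abelian and correspond to roots of $\Delta_K$ [Kl].

Let $x=k/pq$ be the value of $y$ at either endpoint. The regular fiber $\lambda\mu^{pq}$ maps to $(-1)^k$ along the arc, and it equals $\mu^N$ in $\pi_1Y$. Hence $y(\alpha)=m/N$ with $m\equiv k\pmod2$.

**Lemma 5.** *With this notation,*
$$\delta(\alpha)=S(x)-3+2Ny(1-y)-2pq\,x(1-x).$$

*Proof.* Since $H^0(Y;\operatorname{ad}\alpha)=0$, every cocycle vanishes on the central fiber and descends to the triangle group. Each of its three generators contributes a plane of possible values, and the product relation imposes three independent conditions. Thus $h(\alpha)=3$ and $H_*(Y;\operatorname{ad}\alpha)=0$.

Attach a $2$-handle to $Y$ along a regular fiber, with framing $pq$, to obtain $W:Y\to Y'$. Sliding $K$ over the new handle splits off an unknot $O$ with framing $-N$. Hence
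$$Y'=S^3_{pq}(K)\,\#\,S^3_{-N}(O),\qquad \sigma(W)=-\sigma(X).$$

The flat bundle $\operatorname{ad}\alpha$ extends over $W$, and $H_2(W;\operatorname{ad}\alpha)$ has dimension $3$. Since $\pi_1Y'=\mathbb Z/p*\mathbb Z/q*\mathbb Z/N$, the group $H_2(Y';\operatorname{ad}\alpha)\cong H^1(Y';\operatorname{ad}\alpha)$ has dimension $2+2+2-3=3$. It injects into $H_2(W;\operatorname{ad}\alpha)$, because $W$ is obtained from $Y'$ by attaching a $2$-handle. So the twisted intersection form vanishes, and
$$\rho(Y,\operatorname{ad}\alpha)=\rho(Y',\operatorname{ad}\alpha)+3\sigma(X).$$

The rho invariant is additive under connected sum. As $S^3_{pq}(K)$ is a sum of two lens spaces, its rho invariant is constant along the closed arc and can be evaluated at the abelian endpoint. Formula (3) gives
$$\tfrac12\rho(Y',\operatorname{ad}\alpha)=\big(S(x)+1-2pq\,x(1-x)\big)+\big(2Ny(1-y)-1\big).$$
Substituting into (1) proves the lemma. ∎

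**Lemma 6.** *The knot $K$ satisfies (Pₙ).*

*Proof.* Lemma 4 and the symmetry $S(x)=S(1-x)$ give $S\ge\operatorname{nul}$. This settles the abelian case for $n=0$, by (4). For $n>2pq$ we have $2/n<1/pq$, and an abelian $\alpha$ with $\min(y,1-y)\ge3/n$ has $\delta\ge4-18/n>2$.

For nonabelian $\alpha$, the formula of Lemma 5 is invariant under $(x,y)\mapsto(1-x,1-y)$. Choosing the appropriate endpoint, we may assume
$$0<x=k/pq<y=m/N\le1/2.$$

Suppose $n=0$. Then $m\equiv k\pmod 2$ still holds. If $k\ge2$, then $S(x)\ge3$, so $\delta>0$. If $k=1$, then $m\ge3$, so $\delta\ge2-16/pq>0$.

Suppose $n>2pq$. If $k\ge2$, then $\delta\ge2nx(1-x)\ge nx>4$. If $k=1$, then $m>N/pq>3$ and $N\ge19$, so $\delta>-4+8(1-4/N)>2$. ∎

By Proposition 3, $J$ is a tight fibered knot of genus $g=g(K)$. In particular its monodromy is right-veering [HKM]. It remains to identify $J$.

*The knot $J$ is not hyperbolic.* A hyperbolic fibered knot with right-veering monodromy has hyperbolic $0$-surgery [BS3, Corollary 2.5] and hyperbolic negative surgeries [N].

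*The knot $J$ is not a satellite.* Suppose it has a nontrivial companion $C$. The companion torus compresses in the irreducible manifold $Y$. By [G2, Sch], the surgery turns the companion solid torus into a solid torus, and $J$ is a $0$- or $1$-bridge braid in it, of winding number $w\ge2$.

If $n=0$, then $Y\cong S^3_0(C)$, so $g(C)=g$ by [G1]. This contradicts Schubert's inequality $g\ge wg(C)$.

If $n>2pq$, write the braid as $(\sigma_b\cdots\sigma_1)(\sigma_{w-1}\cdots\sigma_1)^t$ with $0\le b\le w-2$. An integer slope yielding a solid torus is within $1$ of $tw+b$ [G3]. So $t<0$, and the exponent sum has absolute value $e=|t|(w-1)-b\ge|t|$. Hence $n\le e+|t|+1\le2e+1$. The Schubert and Bennequin inequalities give $2g\ge2w+(e-w+1)>e+1$. Thus $n<4g<2pq$, a contradiction.

So $J$ is a torus knot $T_{p',q'}$, and it is positive because it is tight. The base orbifolds $S^2(p',q',p'q'+n)$ and $S^2(p,q,pq+n)$ agree. Comparing the two smallest cone orders gives $J=K$. ∎

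## 6. Proofs of Theorem B and Corollary C

**Lemma 7.** *Every knot $K$ satisfies (Pₙ) for all sufficiently large $n$.*

*Proof.* Let $E$ be the knot exterior. Its group is generated by finitely many conjugates of $\mu$, so a representation with small $y$ is close to $\theta$. Near $\theta$, the space $\operatorname{Hom}(\pi_1E,SU(2))$ lies in a manifold of dimension $\dim Z^1=3$, which the abelian representations fill. Tensoring with the sign character treats $y$ near $1$.

So there is $c>0$ such that every representation with $y\notin[c,1-c]$ is abelian and has $S(y)=\operatorname{nul}(y)=0$. For large $n$, formula (4) verifies (Pₙ) for these representations.

The numbers $h(\alpha)$ are bounded independently of $n$. It therefore suffices to prove that, uniformly in $n$ and in $\alpha$ with $y\in[c,1-c]$,
$$\rho(Y,\operatorname{ad}\alpha)=4ny(1-y)+O(1).\tag{8}$$

Fix a metric on $\partial E$. We use the rho invariant of Kirk and Lesch for manifolds with this boundary. It is defined using Atiyah–Patodi–Singer boundary conditions and a Lagrangian in the boundary cohomology. We need two of their results [KL, Theorem 3.2 and §8].

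1. The invariant is additive under gluing and independent of the Lagrangian, up to errors bounded in terms of the dimension of the boundary cohomology.
2. Along paths of flat $SU(2)$ connections, $e^{\pi i\rho}$ is a parallel section of the determinant line bundle of the boundary family. In particular, where the manifold and its boundary are acyclic, $d\rho$ is the pullback of a fixed smooth $1$-form on the space of acyclic flat boundary connections.

Write $Y=E\cup Q_n$, where $Q_n$ is the filling solid torus. The representations of $\pi_1E$ with $y\in[c,1-c]$ form a compact set, independent of $n$, on which the boundary cohomology has constant dimension. With a fixed Lagrangian they give a compact continuous family of self-adjoint elliptic boundary problems. The eta invariants of such a family are bounded, so $\rho(E,\operatorname{ad}\alpha)=O(1)$.

On $Q_n$, the complexified adjoint bundle is $\mathbb C\oplus\mathbb C_y\oplus\mathbb C_{-y}$. Move $y$ to a nearest $y'\in\frac1n\mathbb Z$. The boundary holonomy parameters $(y,ny)$ move a distance at most $1$. For large $n$ they stay in a fixed compact set on which $\mathbb C_y\oplus\mathbb C_{-y}$ is acyclic over both $Q_n$ and its boundary. By result 2, the rho invariant of $Q_n$ changes by $O(1)$.

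At $y'$ the representation extends over $S^3_{-n}(O)$, the union of $Q_n$ with the unknot exterior. That exterior contributes $O(1)$, by the same compactness argument. Result 1 and formula (3) now give
$$\rho(Y,\operatorname{ad}\alpha)=4ny'(1-y')+O(1).$$
Since $|y-y'|\le1/n$, this proves (8). ∎

*Proof of Theorem B.* The unknot is covered by [KMOS], so let $K$ be nontrivial. For large $n$, Lemma 7 and Proposition 3 show that any $J$ with the same $(-n)$-surgery is an instanton L-space knot of genus $g(K)$. The threshold depends only on $K$. Both knots are prime by (I5).

For a prime knot $K$, McCoy gives a constant $M(K)$ such that no other prime knot of genus at most $g(K)$ shares its $r$-surgery when $|r|>M(K)$ [M1, Theorem 2.10]. Hence $J=K$ for large $n$. ∎

*Proof of Corollary C.* For a Heegaard Floer L-space knot, all but finitely many non-integer slopes are characterizing, as are all sufficiently large positive slopes [M1, Corollary 1.4 and Theorem 1.7]. Theorem B supplies all but finitely many negative integers. Lens spaces are L-spaces in both theories, and the conclusion is invariant under mirroring. ∎
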